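\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}\newcommand{\M}{\mathbb M}
\newcommand{\dd}{\mathrm d}\newcommand{\ee}{\mathrm e}\newcommand{\eps}{\varepsilon}
\newcommand{\fv}{\mathfrak v}\newcommand{\fu}{\mathfrak u}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
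\newcommand{\bx}{\mathbf x}\newcommand{\tx}{\tilde{\mathbf x}}
\newcommand{\inn}{\mathrm{in}}\newcommand{\out}{\mathrm{out}}
\newcommand{\ang}[1]{\langle #1\rangle}\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\ol}{\overline}\newcommand{\wh}{\widehat}\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\dist}{dist}

\title{The Euclidean $\phi^4_2$ theory as a limit of a dilute trapped Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the complex Euclidean $\phi^4_2$ theory from the grand canonical Gibbs state of a trapped two-dimensional Bose gas, with no lower bound on the range of the repulsive interaction. In the dilute regime, where this range is much smaller than the distance between particles, the interaction may have any shape, including a hard core, and the coupling constant is fixed by the scattering length. The trap may grow like any power $\theta>2$, which is the whole range in which the Wick-ordered interaction exists. We prove convergence of the relative partition function, and of all reduced density matrices in $L^r$ for $1\le r<\infty$. After Wick ordering the convergence is uniform, except very close to a collision. The proof works throughout with a positive measure on Brownian loops.
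\end{abstract}

\section{Introduction}

The complex Euclidean $\phi^4_2$ theory with external potential $U$ and coupling constant $\lambda>0$ is the formal probability measure
\begin{equation}\label{formal}
\frac1c\exp\Bigl(-\int_{\R^2}\bar\phi\Bigl(-\frac\Delta2+U\Bigr)\phi-\frac\lambda2\int_{\R^2}|\phi|^4\Bigr)\,\mathrm D\phi .
\end{equation}
Its construction requires Wick ordering and goes back to Nelson \cite{Nel}; see \cite{Sim}. In the physics of cold atoms, \eqref{formal} describes a dilute two-dimensional Bose gas in its fluctuation region \cite{PRS}.

The gas is governed by the Hamiltonians $\sum_i(-\Delta_i/2+U(x_i))+\sum_{i<j}w(x_i-x_j)$, in the grand canonical ensemble at inverse temperature $\nu\to0$ and with a renormalised chemical potential. Its density is of order $\nu^{-1}\log\nu^{-1}$. If $w$ has range $\eps=\nu^\eta$, the gas is therefore \emph{dilute} precisely when $\eta>1/2$.

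Existing derivations of \eqref{formal} take $w=\nu\eps^{-2}v(\cdot/\eps)$ with a fixed profile $v$. On the torus, the first is due to Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS25}, for $\eps$ larger than any power of $\nu$. Small $\eta>0$ were reached in \cite{NZZ,NYZ}, $\eta<1/24$ by Jougla and Rougerie \cite{JR}, and $\eta<1/2$ by Liang \cite{Lia}. The trapped gas was treated by Caraci, Knowles, Ranallo and Torres Giesteira \cite{CKRT}, for $U\gtrsim|x|^\theta$ with $\theta>10$ and $\eps\ge\exp(-(\log\nu^{-1})^{1/2-c})$. None of these results reaches the dilute regime, which is posed as an open problem in \cite{JR}.

In this paper we treat the trapped gas for every $\theta>2$ and remove the lower bound on $\eps$. We cover all $\eta>0$, and also exponentially small ranges such as that of hard discs of diameter $\ee^{-2\pi/(\lambda\nu)}$. At such ranges the Born approximation fails, and $\lambda$ is determined by the two-body scattering problem.

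We end by mentioning related work. The derivation of nonlinear Gibbs measures from Bose gases began with \cite{LNR15}, and fixed interactions in two and three dimensions were treated in \cite{LNR21,FKSS22}. Our starting point is Ginibre's loop representation \cite{Gin}, which was used for lattice field limits in \cite{FKSS23}. That the free gas is a Cox process goes back to \cite{Mac}; see \cite{DNR} for a recent use in interacting systems. It is the position-space form of the upper symbol on which \cite{Lia} is based. Our replacement of a hard potential by a soft one plays the role of Dyson's lemma in the theory of the ground state energy \cite{LY}.

\section{Setup and main results}

\subsection{The one-particle Hamiltonian}
Write $\ang x=(1+|x|^2)^{1/2}$ and $B_r=\{|x|\le r\}$. On $L^2(\R^2)$ let $h=-\Delta/2+U$.

\begin{assumption}\label{assU}
The function $U\colon\R^2\to(0,\infty)$ is Borel, and for some $\theta>2$ and $c,C>0$,
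\begin{equation}\label{temp}
U(x)\ge c\ang x^\theta,\qquad U(x)\le CU(y)\bigl(1+|x-y|\sqrt{U(y)}\bigr)\quad\text{for }|x-y|\le1 .
\end{equation}
\end{assumption}

We have absorbed the mass $\kappa$ of \cite{CKRT} into $U$. Both classes of potentials in \cite{CKRT} satisfy \eqref{temp}. This is clear for their class (P), where $U\asymp\ang x^\theta$. In their class (D) one has $|\nabla U|\le CU(y)^{3/2}$ on the unit ball around $y$.

\subsection{Classical field theory}
Let $h=\sum_kE_ku_ku_k^*$ and $G=h^{-1}$. The free field is $\phi=\sum_kE_k^{-1/2}\mathsf X_ku_k$, with independent standard complex Gaussians $\mathsf X_k$. Set
\[
V=\frac\lambda2\int\wick{|\phi(x)|^4}\,\dd x,\qquad \zeta=\E\,\ee^{-V},\qquad \Phi_{\bx,\tx}(\phi)=\prod_{i=1}^p\bar\phi(\tilde x_i)\phi(x_i),
\]
where $V$ is the $L^2$ limit of its spectral truncations. The correlation functions and their Wick-ordered versions are
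\[
\gamma_p=\zeta^{-1}\E[\Phi(\phi)\,\ee^{-V}],\qquad \wh\gamma_p=\zeta^{-1}\E[\wick{\Phi(\phi)}\,\ee^{-V}].
\]

\subsection{Quantum many-body system}
Let $G_\nu=\nu(\ee^{\nu h}-1)^{-1}$ and $\varrho(x)=G_\nu(x,x)$. To a symmetric kernel $K\ge0$ we attach the Hartree--Fock counterterms
\[
m_K(x)=\int K(x,y)\bigl(\varrho(y)+G_\nu(x,y)\bigr)\dd y,\qquad
e_K=\frac12\iint K(x,y)\bigl(\varrho(x)\varrho(y)+G_\nu(x,y)^2\bigr)\dd x\,\dd y .
\]
An even function or measure $\fv$ is identified with the kernel $\fv(x-y)$.

\begin{assumption}\label{assw}
Fix $\alpha>0$. The interaction $w=w_\nu\colon\R^2\to[0,\infty]$ is even, Borel, and vanishes outside $B_\eps$, where $\eps=\eps(\nu)\to0$. One of the following holds.
\begin{itemize}[leftmargin=4em]
\item[\textbf{(Dil)}] $\eps\le\nu^{1/2+\alpha}$. In this case let $f$ solve $-\Delta f+wf=0$ in $B_1$ with $f=1$ on $\partial B_1$, and set $\fv=\nu^{-1}\Delta f$.
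\item[\textbf{(Soft)}] $\eps\ge\nu^{1/2+\alpha}$ and $w=\nu v^\eps$, where $v^\eps=\eps^{-2}v(\cdot/\eps)$ for a fixed Lipschitz function $v\ge0$ with $v(0)>0$. In this case set $\fv=v^\eps$.
\end{itemize}
Moreover, $\lambda_\nu:=\int\fv\to\lambda\in(0,\infty)$ as $\nu\to0$.
\end{assumption}

For unbounded $w$, the function $f$ is the decreasing limit of the solutions for $w\wedge n$, and $\fv$ is a positive measure. For radial $w$ with scattering length $\mathfrak a$, one has $\lambda_\nu=2\pi/(\nu\log\mathfrak a^{-1})$ in case (Dil).

Let $m$ be any Borel function with $\sup|m-m_\fv|\le\nu^\alpha$, for instance $m=m_\fv$. On the bosonic Fock space we define
\begin{equation}\label{H}
H=\bigoplus_{n\ge0}\nu\Bigl(\sum_{i=1}^n(h-m)_i+\sum_{i<j}w(x_i-x_j)\Bigr)+\int m\varrho-e_\fv,\qquad H^0=\bigoplus_{n\ge0}\nu\sum_{i=1}^nh_i .
\end{equation}
For unbounded $w$, the operator $\ee^{-H}$ is defined by the Feynman--Kac formula. Set $\cZ=\Tr\ee^{-H}/\Tr\ee^{-H^0}$ and
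\[
\Gamma_p(\bx,\tx)=\frac{\Tr\bigl(a^*(\tilde x_1)\cdots a^*(\tilde x_p)a(x_1)\cdots a(x_p)\,\ee^{-H}\bigr)}{\Tr\ee^{-H}} .
\]
Let $\Gamma_p^0$ be the same quantity for $H^0$, and let $\mathcal P_p$ denote symmetrisation. As in \cite{FKSS22,CKRT}, the Wick-ordered reduced density matrix is
\begin{equation}\label{wickG}
\wh\Gamma_p=\sum_{k=0}^p\binom pk^2(-1)^{p-k}\,\mathcal P_p(\Gamma_k\otimes\Gamma^0_{p-k})\mathcal P_p .
\end{equation}
The same formula relates $\wh\gamma_p$ to the $\gamma_k$.

\subsection{Results}

\begin{theorem}\label{main}
Suppose that Assumption \ref{assU} holds. There is $\alpha_0=\alpha_0(\theta)>0$ such that, under Assumption \ref{assw} with $\alpha\le\alpha_0$, the following holds as $\nu\to0$ for some $c_0>0$ and all $p\ge1$.
\begin{enumerate}[label=(\roman*)]
\item $\cZ\to\zeta$.
\item $\nu^p\wh\Gamma_p\to\wh\gamma_p$ and $\nu^p\Gamma_p\to\gamma_p$ in $L^r(\R^{4p})$ for every $1\le r<\infty$.
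\item $\nu^p\wh\Gamma_p\to\wh\gamma_p$ uniformly on the set where $|x_i-x_j|,|\tilde x_i-\tilde x_j|\ge\eps+\exp(-\nu^{-c_0})$ for all $i\ne j$. If $\sup w\le\exp(\nu^{-c_0})$, the convergence is uniform on all of $\R^{4p}$.
\end{enumerate}
\end{theorem}

\begin{example}
\begin{enumerate}[label=(\roman*)]
\item Hard discs, $w=\infty\cdot\ind_{B_\eps}$ with $\eps=\ee^{-2\pi/(\lambda\nu)}$, satisfy (Dil). Here $\fv$ is the uniform measure of mass $\lambda$ on $\partial B_\eps$.
\item Let $w=\nu v^\eps$ with $v$ as in (Soft) and $\int v=1$. Let $\eps\to0$ at any rate such that $\nu\log\eps^{-1}\to s\in[0,\infty)$. Then Theorem \ref{main} applies with $\lambda=(1+s/2\pi)^{-1}$. Indeed, in case (Dil), formula \eqref{f} below gives $f=1-\frac{\nu\lambda_\nu}{2\pi}\log\eps^{-1}+O(\nu)$ on $B_\eps$, and $\lambda_\nu=\int v^\eps f$. For $\eps=\nu^\eta$ with any $\eta>0$ we get $\lambda=1$ and convergence in $L^1\cap L^\infty$.
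\end{enumerate}
\end{example}

\begin{remark}
The condition $\theta>2$ is optimal. If $U\asymp\ang x^\theta$ with $0<\theta\le2$, then $G(x,y)\gtrsim1$ for $|x-y|\le\ang x^{-\theta/2}$. Hence $\iint G^4=\iint G=\infty$, so $V$ does not exist in $L^2$ and the free two-point function is not integrable.

Some restriction in (iii) is also necessary. For hard discs, $\Gamma_2$ vanishes when all four arguments lie in $B_{\eps/4}$. There $\nu^2\wh\Gamma_2=-\nu^2\Gamma_2^0+O(\log\nu^{-1})$, which diverges like $(\log\nu^{-1})^2$.
\end{remark}

The Hamiltonian of \cite{CKRT} is not normal ordered and has classical counterterms. With $\hat\rho(x)=\nu a^*(x)a(x)$, it reads
\begin{equation}\label{Hsrc}
H^0+\frac12\bigl\langle\hat\rho-\varrho,\,v^\eps*(\hat\rho-\varrho)\bigr\rangle-\ang{\tau^\eps,\hat\rho-\varrho}-E^\eps,
\end{equation}
where $\tau^\eps(x)=\int v^\eps(x-y)G(x,y)\dd y$ and $E^\eps=\frac12\iint v^\eps(x-y)G(x,y)^2\dd x\,\dd y$. For this Hamiltonian we obtain the following.

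\begin{cor}\label{cor}
Suppose that Assumption \ref{assU} holds. Let $v\ge0$ be smooth, even, compactly supported and of positive type, with $\int v=1$. Consider \eqref{Hsrc} as $\eps,\nu\to0$ with $\eps\ge\nu^\eta$, and take $\lambda=1$. If $\eta<1/2$, then $\nu^p\wh\Gamma_p\to\wh\gamma_p$ in $L^1\cap L^\infty$ for all $p$. If $\eta<1/2-1/\theta$, then also $\cZ\to\zeta$.
\end{cor}

\begin{remark}
We always assume that the interaction is pointwise nonnegative, as does \cite{Lia}. Potentials of positive type that change sign are allowed in \cite{CKRT} but not here. As in the main theorem of \cite{CKRT}, we regard the dressed potential $U$ as given, and we do not discuss the counterterm problem.
\end{remark}

\section{Strategy of the proof}\label{sec:strat}

Constants may depend on $U,v,\lambda,\alpha,p$ and on integrability exponents, but not on $\nu$ or $w$. Throughout, $\nu$ is small and
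\[
\Lambda=\log\nu^{-1},\qquad \xi=1-2/\theta\in(0,1).
\]
We take $\alpha_0$ small depending on $\theta$, and then fix $a>0$ much smaller than $\alpha$. A quantity is \emph{negligible} if it is $O(\exp(-\nu^{-c}))$ for some $c>0$.

We may assume that $w$ is bounded, so that $\fv=wf/\nu$ in case (Dil). To see this, replace $w$ by $w\wedge n$ and $m$ by $m+m_{\fv_n}-m_\fv$, and let $n\to\infty$ at fixed $\nu$. Then $\fv_n\to\fv$ weakly and the counterterms converge. So do $\cZ$ and, pointwise, $\Gamma_p$, by dominated convergence in \eqref{gin} and Lemma \ref{stab}. The norms in Theorem \ref{main} are lower semicontinuous under pointwise limits, so it suffices to apply the theorem with $n=n(\nu)$ large enough.

Define $\ell(z)=\int\fv(y)\log_+|y-z|^{-1}\dd y$. We call $(\bx,\tx)$ \emph{regular} if $\ell(x_i-x_j),\ell(\tilde x_i-\tilde x_j)\le\nu^{-a}$ for all $i\ne j$. We have $\ell(z)\lesssim1+\log_+\dist(z,B_\eps)^{-1}$ and $\ell\lesssim\log(2+\sup\fv)$. Hence the sets in Theorem \ref{main}(iii) consist of regular points for $c_0=a/2$, and in case (Soft) every point is regular. Jensen's inequality gives $\int_{B_2}\ee^{\ell/\lambda_\nu}\lesssim1$, and so
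\begin{equation}\label{irr}
|\{\ell>\nu^{-a}\}|\lesssim\exp(-c\nu^{-a}).
\end{equation}

As in \cite{FKSS25,CKRT}, we pass through a nonlocal field theory. Let $\phi_\nu=(hG_\nu)^{1/2}\phi$, which has covariance $G_\nu\le G$, and set
\[
W_K=\frac12\iint K(x,y)|\phi_\nu(x)|^2|\phi_\nu(y)|^2\dd x\,\dd y-\int m_K\bigl(|\phi_\nu|^2-\varrho\bigr)-e_K .
\]
Let $L=\nu^{-a}$ and $\delta=\nu^{1/30}$. Let $\chi=\chi_0(\cdot/L)$ with $\chi_0$ Lipschitz and $\ind_{B_1}\le\chi_0\le\ind_{B_2}$. Fix a smooth even probability density $\beta$ supported in $B_1$ with $\beta(0)>0$, and write $\beta_s=s^{-2}\beta(\cdot/s)$. Put $\fu=\fv$ if $\eps\ge\delta$ and $\fu=\lambda_\nu\beta_\delta$ otherwise. The intermediate interaction is
\[
\cW=W_{K_*},\qquad K_*(x,y)=\chi(x)\fu(x-y)\chi(y).
\]

\begin{prop}\label{propQ}
For $p\ge0$, uniformly over regular $(\bx,\tx)$,
\begin{equation}\label{Q}
\cZ\,\nu^p\Gamma_p(\bx,\tx)=\E\bigl[\Phi_{\bx,\tx}(\phi_\nu)\,\ee^{-\cW}\bigr]+O(\nu^c).
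\end{equation}
The same estimate holds with $\Gamma_p$ and $\Phi$ integrated over $\R^{4p}$. Moreover, the restriction of $\nu^p\wh\Gamma_p$ to the irregular points tends to zero in $L^r$ for $2\le r<\infty$.
\end{prop}

\begin{prop}\label{propC}
We have $\ee^{-\cW}\to\ee^{-V}$ in $L^q$ for all $q<\infty$. Moreover, $\wh\gamma_p$ is bounded, and $\E[\wick{\Phi(\phi_\nu)}\,\ee^{-\cW}]\to\zeta\wh\gamma_p$ uniformly on $\R^{4p}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The case $p=0$ gives (i). Since $\nu^k\Gamma_k^0=\E\Phi(\phi_\nu)\lesssim\Lambda^k$, formula \eqref{wickG} is Wick ordering with respect to $G_\nu$. Thus on regular points
\[
\cZ\,\nu^p\wh\Gamma_p=\E[\wick{\Phi(\phi_\nu)}\,\ee^{-\cW}]+O(\nu^c\Lambda^p),
\]
which gives (iii).

By Section \ref{sec:green}, $G_\nu\to G$ in $L^r$ for $1\le r<\infty$. With \eqref{irr}, it follows that $\nu^p\Gamma_p\to\gamma_p$ locally in measure. As $\iint G<\infty$, the Gaussian variable $\int\phi$ exists, and $\int\phi_\nu\to\int\phi$ in $L^2$. The integrated form of \eqref{Q} therefore yields
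\[
\int\nu^p\Gamma_p\to\zeta^{-1}\E\Bigl[\Bigl|\int\phi\Bigr|^{2p}\ee^{-V}\Bigr]=\int\gamma_p .
\]
Since $\Gamma_p\ge0$, Scheff\'e's lemma gives $\nu^p\Gamma_p\to\gamma_p$ in $L^1$, and then $\nu^p\wh\Gamma_p\to\wh\gamma_p$ in $L^1$ by \eqref{wickG}. The functions $\nu^p\wh\Gamma_p$ are bounded in $L^r$ for every $r<\infty$, by the above and the last claim of Proposition \ref{propQ}. Interpolating and inverting \eqref{wickG} gives (ii).
\end{proof}

The proof of Proposition \ref{propQ} has three parts. First, we condition the loops on their positions at time spacing $\tau\approx\nu^{2-\xi/2}$. The particles then form small independent clusters, and the scattering equation replaces $w$ by $\nu\fv$ with relative error about $\nu^{1-\xi/2}$. The total interaction energy is about $\nu^{-2/\theta}=\nu^{\xi-1}$, so this is accurate enough. Second, in $B_{2L}$ we compare the resulting soft interaction with $\cW$. The error is polynomially small and sits in the exponent, so the size of the counterterms does not amplify it. Third, outside $B_L$ the interaction has small variance, and by repulsion this is enough to control its exponential moments.

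\subsubsection*{Outline of the paper}
Section \ref{sec:class} proves Proposition \ref{propC}. Section \ref{sec:loop} sets up the loop representation, and Section \ref{sec:scat} treats the scattering. Proposition \ref{propQ} is proved in Section \ref{sec:quant}, and Corollary \ref{cor} in Section \ref{sec:cor}.

\section{Proof of Proposition \ref{propC}}\label{sec:class}

\subsection{The Green function}\label{sec:green}
Let $p_t$ and $\psi_t$ be the kernels of $\ee^{-th}$ and $\ee^{t\Delta/2}$. A path from $x$ that stays in $\{|y|\ge|x|/2\}$ has Feynman--Kac weight at most $\ee^{-ct\ang x^\theta}$. The other paths contribute at most $C\psi_{2t}(x-y)\ee^{-ct-c|x|^2/t}$. Hence, for every $k$,
\begin{equation}\label{hk}
p_t(x,y)\lesssim_k\psi_{2t}(x-y)\,\ee^{-ct}(1+t\ang x^\theta)^{-k}.
\end{equation}
Set $g_t=\nu\sum_{n\ge0}p_{t+n\nu}$, so that $g_\nu=G_\nu$. Summing and integrating \eqref{hk} gives
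\begin{gather}
\Tr\ee^{-th}\lesssim t^{-1-2/\theta}\ee^{-ct},\qquad \Tr G_\nu\lesssim\nu^{-2/\theta},\qquad \Tr hG_\nu\lesssim\nu^{-1-2/\theta},\label{tr}\\
g_t\lesssim\Lambda+\nu/t,\qquad \int g_t(x,y)\dd y\lesssim\nu+\ang x^{-\theta}\qquad(t>0),\label{g1}\\
g_t(x,y)\lesssim\Lambda(1+\nu\ang x^\theta)^{-2},\qquad \int g_t(x,y)\dd y\lesssim\ang x^{-\theta}\qquad(t\ge\nu/2).\label{g2}
\end{gather}
The time integral of the right-hand side of \eqref{hk} dominates both $G$ and $G_\nu$. It is $O(1+\log_+|x-y|^{-1})$, and it lies in $L^r(\R^4)$ for all $1\le r<\infty$ because $\theta>2$. Since $G_\nu\to G$ in $L^2$, the convergence holds in all these spaces.

\begin{lemma}\label{cov}
Let $A$ be a function of $h$ with $0\le A\le h^{-1}$, and let $r\in\{2,4\}$. For some $c=c(\theta)>0$, its kernel satisfies
\[
\|A\|_r\lesssim1,\qquad\|A\ind_{h\ge N}\|_r\lesssim N^{-c},\qquad\|A(\cdot+z,\cdot)-A\|_r\lesssim|z|^c .
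\]
\end{lemma}
\begin{proof}
The operator $A_j=A\ind_{2^j\le h<2^{j+1}}$ satisfies $0\le A_j\lesssim2^{-j}\ee^{-2^{-j}h}$. Hence $\|A_j\|_\infty\lesssim1$, $\|A_j\|_2^2\lesssim2^{-\xi j}$ by \eqref{tr}, and $\|\nabla_xA_j\|_2\lesssim2^{j/2}\|A_j\|_2$. Interpolate and sum over $j$.
\end{proof}

\subsection{Partition function}
We use two standard facts \cite{Sim}. A Gaussian polynomial of degree at most four satisfies $\|F\|_k\lesssim k^2\|F\|_2$ (hypercontractivity). For jointly Gaussian fields $F_i$ with covariances $C_i$, Wick's theorem and H\"older's inequality give
\begin{equation}\label{mono}
\Bigl\|\int n(x)\,\wick{F_1(x)\cdots F_r(x)}\,\dd x\Bigr\|_2^2\le r!\,\|n\|_\infty^2\prod_{i=1}^r\|C_i\|_r .
\end{equation}
Expanding in Wick monomials, $W_K=V_K+R_K$ with
\[
V_K=\frac12\iint K\,\wick{|\phi_\nu(x)|^2|\phi_\nu(y)|^2},\qquad R_K=-\frac12\iint K\,G_\nu(x,y)\,\wick{|\phi_\nu(x)-\phi_\nu(y)|^2}.
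\]
Let $V_\chi=\frac{\lambda_\nu}2\int\chi^2\wick{|\phi_\nu|^4}$, and let $\cF_N$ be generated by the $\mathsf X_k$ with $E_k<N$.

\begin{lemma}\label{L2}
Let $K(x,y)=\chi(x)u(x-y)\chi(y)$, where $u\ge0$ is even, has integral $\lambda_\nu$, and is supported in $B_r$ with $r\le1$. Then, with $c=c(\theta)>0$,
\[
\|R_K\|_2+\|V_K-V_\chi\|_2\lesssim r^c,\qquad\|W_K-\E[W_K|\cF_N]\|_2\lesssim N^{-c}.
\]
Moreover, $V_\chi\to V$ in $L^2$.
\end{lemma}
\begin{proof}
Fix $z=y-x$, telescope the differences of Wick monomials, and apply \eqref{mono} and Lemma \ref{cov}. A factor $\phi_\nu(\cdot+z)-\phi_\nu$ gains $|z|^c$, which also absorbs the bound $G_\nu(x,x+z)\lesssim1+|\log|z||$ in $R_K$. A factor $\ind_{h\ge N}\phi_\nu$ gains $N^{-c}$. Replacing $\chi(x+z)$ by $\chi(x)$ costs $O(|z|)$. Integrating against $u(z)\dd z$ gives both bounds.

The covariance of $\phi-\phi_\nu$ tends to zero in $L^4$, since each of its dyadic pieces does. Together with $\iint_{|x|\ge L}G^4\to0$, this gives the last claim.
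\end{proof}

The next lemma combines Nelson's estimate \cite{Nel} with the Neumann conditioning of Guerra, Rosen and Simon \cite{GRS}.

\begin{lemma}\label{nelson}
For every $q\in[1,\infty)$ we have $\E\,\ee^{-q\cW}\lesssim1$.
\end{lemma}
\begin{proof}
The variable $R_{K_*}$ lies in the second chaos and tends to zero in $L^2$, so it suffices to treat $V_{K_*}$. With $r=\max(\eps,\delta)$, the function $\fu$ is supported in $B_r$ and satisfies $\fu\gtrsim r^{-2}$ on $B_{cr}$.

For $j\in\Z^2$ let $Q_j=j+[-2,2]^2$. If $|x-y|\le1$, the number $n(x,y)$ of squares containing both $x$ and $y$ lies in $[1,25]$. Thus $K_*=\sum_jK_j$ with $K_j=K_*\ind_{Q_j\times Q_j}/n$. Let $\phi^j$ be independent Gaussian fields on $Q_j$ with covariance $C_j=(-\Delta_{\rm Neu}/2+M_j)^{-1}$, where $M_j=c\ang j^\theta\le\inf_{Q_j}U$. The squares indexed by one coset of $5\Z^2$ are disjoint, and on their union $G_\nu\le G\le\bigoplus_jC_j$ as quadratic forms. So $\bigoplus_j\phi^j$ has the law of $\phi_\nu$ plus an independent Gaussian field there. H\"older's and Jensen's inequalities give
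\[
\E\,\ee^{-qV_{K_*}}\le\prod_j\bigl(\E\,\ee^{-25qV_j}\bigr)^{1/25},\qquad V_j=\frac12\iint K_j\,\wick{|\phi^j(x)|^2|\phi^j(y)|^2}.
\]

Write $C_j$ as a time integral of the Neumann heat kernel, which is $O(1+\psi_{2t}(x-y))$. Let $C_{j,N}$ be the part with $t>1/(NM_j)$, where $N\ge2$. Then
\[
\|C_{j,N}\|_\infty\lesssim\log N,\qquad\|C_j\|_4\lesssim M_j^{-1/4},\qquad\|C_j-C_{j,N}\|_4\lesssim(NM_j)^{-1/4}.
\]
Let $V_{j,N}$ be the analogue of $V_j$ for the component $\phi^{j,N}$ of $\phi^j$ with covariance $C_{j,N}$. By \eqref{mono}, $\|V_j\|_2^2\lesssim M_j^{-1}$ and $\|V_j-V_{j,N}\|_2^2\lesssim N^{-1/4}$.

Put $S=\int_{Q_j}\chi|\phi^{j,N}|^2$. Divide $Q_j$ into $O(r^{-2})$ squares of diameter at most $cr$. By Cauchy--Schwarz, the quartic term of $V_{j,N}$ is at least $cS^2$. The quadratic terms are $O(S\log N)$, and the constant term is nonnegative. Hence $V_{j,N}\ge-C\log^2N$. Hypercontractivity now yields
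\[
\P(V_j<-C\log^2N-1)\lesssim\exp(-cN^{1/16}),
\]
so $\E\,\ee^{-qV_j}\lesssim1$ for every $q$, uniformly in $j$. Since $\E V_j=0$, Taylor's formula improves this to
\[
\E\,\ee^{-qV_j}\le1+q^2\E[V_j^2(1+\ee^{-qV_j})]\le1+C_qM_j^{-1}.
\]
Finally, $\sum_jM_j^{-1}<\infty$ because $\theta>2$.
\end{proof}

Lemmas \ref{L2} and \ref{nelson} prove the first claim of Proposition \ref{propC}.

\subsection{Correlation functions}
By the same two lemmas, and by H\"older's and Jensen's inequalities,
\[
\|\ee^{-\cW}-\ee^{-\E[\cW|\cF_N]}\|_2\lesssim N^{-c}.
\]
The same holds for $V$. Split $\phi_\nu=\sum_j\ind_{2^j\le h<2^{j+1}}\phi_\nu$. Each piece has bounded pointwise variance, by the proof of Lemma \ref{cov}. Expand $\wick{\Phi(\phi_\nu)}$ accordingly. There are $O((1+|j|)^{2p})$ Wick monomials whose largest index is $j$. Each is bounded in $L^2$ and has zero conditional expectation given $\cF_{2^j}$, so its expectation against $\ee^{-\cW}$ is $O(2^{-cj})$. The expansion therefore converges uniformly in $\bx$, $\tx$ and $\nu$, and the same is true for $\phi$ and $V$. Each term converges uniformly in $\bx,\tx$ as $\nu\to0$, since it involves finitely many bounded eigenfunctions. This completes the proof of Proposition \ref{propC}.

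\section{Loop representation}\label{sec:loop}

\subsection{Loops and open paths}
Let $\mathbb W^T_{x,y}$ be the Wiener measure on paths from $x$ to $y$ of duration $T$, with mass $\psi_T(x-y)$. Let $\mathbf W^T_{x,y}=\ee^{-\int U}\mathbb W^T_{x,y}$, and set
\[
\mu=\sum_{n\ge1}\frac1n\int\mathbf W^{n\nu}_{x,x}\,\dd x,\qquad\mu_{x,y}=\nu\sum_{n\ge1}\mathbf W^{n\nu}_{x,y}.
\]
Let $\P$ also denote the law of the Poisson process $\cL$ of loops with intensity $\mu$. We add $p$ open paths by setting
\[
\M_{\bx,\tx}=\P\otimes\sum_{\pi\in S_p}\bigotimes_{i=1}^p\mu_{x_i,\tilde x_{\pi(i)}} .
\]
The symbol $\M$ stands either for $\M_{\bx,\tx}$ (\emph{pinned ends}) or for its integral over $\R^{4p}$ (\emph{free ends}). Correspondingly, $\Phi$ stands for $\Phi_{\bx,\tx}(\phi_\nu)$ or its integral. In both cases $\|\Phi\|_2$ and the total mass $|\M|$ are $O(\Lambda^p)$. We call $\M$ \emph{admissible} if its ends are free or pinned at a regular point.

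Cutting all paths at the multiples of $\nu$ produces \emph{legs} $\omega_1,\dots,\omega_N\colon[0,\nu]\to\R^2$. Let $X_t=\{\omega_i(t)\}$, and let $X$ be $X_0$ without the starting points of the open paths. For a configuration $Y$ set
\[
\rho_Y=\nu\sum_{y\in Y}\delta_y,\qquad\Sigma_K(Y)=\frac{\nu^2}2\sum_{x\ne y\in Y}K(x,y).
\]
Let $\rho$ and $I_K$ be the averages of $\rho_{X_t}$ and $\Sigma_K(X_t)$ over $t\in[0,\nu]$. Ginibre's representation \cite{Gin,FKSS23}, which is the Feynman--Kac formula organised by cycles, states that
\begin{equation}\label{gin}
\cZ\,\nu^p\Gamma_p(\bx,\tx)=\int\ee^{-W}\dd\M_{\bx,\tx},\qquad W=I-\ang{m,\rho-\varrho}-e_\fv,
\end{equation}
where $I=\sum_{i<j}\int_0^\nu w(\omega_i-\omega_j)\dd t$.

Moments under $\M$ obey \emph{Wick's rule}. Mark finitely many particles at given times, distinct if their times agree, and give each the weight $\nu$. The expected density of their positions is a sum over all ways of drawing directed lines. Each marked point has one incoming and one outgoing line. Each $x_i$ has one outgoing line and each $\tilde x_i$ one incoming line, at time $0$. A line from $(t,y)$ to $(t',y')$ carries the factor $g_s(y,y')$, where $s\in(0,\nu]$ and $s\equiv t'-t$ mod $\nu$. This follows by summing over the number of legs between consecutive marked points of each path. In particular, $\E\rho_{X_t}=\varrho$, $\E\Sigma_K(X_t)=e_K$, and $\int N^4\dd\M\le\nu^{-C}$.

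\begin{lemma}\label{paths}
Let $s=\nu/M$ with an integer $M\le\nu^{-1}$, and let $R\ge1$. Consider the event that, on some interval $[ks,(k+1)s]$, some leg has diameter larger than $R\sqrt s$ or has $\int U>R^2$. Its $\M$-measure is at most $\nu^{-C}\ee^{-cR^2}$.
\end{lemma}
\begin{proof}
Let $A$ be this event for a single path of duration $T$. By Cauchy--Schwarz,
\[
\mathbf W^T_{x,y}(A)^2\le p_T(x,y)\int_A\ee^{-\int U}\dd\mathbb W^T_{x,y}\le p_T(x,y)\,\nu^{-C}(1+T)\ee^{-cR^2}.
\]
Now sum over $T$ and integrate over the endpoints using \eqref{hk}.
\end{proof}

\subsection{The configuration at a fixed time}
Given $\phi_\nu$, let $\Pi$ be a Poisson process on $\R^2$ with intensity $|\phi_\nu|^2/\nu$.

\begin{lemma}\label{cox}
\begin{enumerate}[label=(\roman*)]
\item For bounded $F$ we have $\int F(X)\dd\M=\E[\Phi\,F(\Pi)]$.
\item For $0<t<\nu$ there is $X_t'\subset X_t$, omitting at most $2p$ points, such that $\M(X_t'\in B)\le\nu^{-C}\P(\Pi\in B)^{1/2}$ for all events $B$.
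\item For $n\ge1$, the probability that some ball of radius $\sqrt\nu$ contains more than $n$ points of $\Pi$ is at most $\nu^{-C}\ee^{-cn/\Lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Wick's rule, the two sides of (i) have the same factorial moments. These determine both measures, because the number of points has an exponential moment.

For (ii), omit the first and the last point of each open path in $X_t$. An open path with one leg then disappears and contributes a bounded factor. Any other open path consists of an initial piece of weight $p_t(x,y)$, a final piece of weight $p_{\nu-t}(y',\tilde x)$, and a path with law $\mu_{y,y'}$ in between. The law of the loops is invariant under time shifts. By (i) and Cauchy--Schwarz, the measure of $\{X'_t\in B\}$ at fixed $y_i,y_i'$ is thus at most $C\,\P(\Pi\in B)^{1/2}\prod_i(\varrho(y_i)\varrho(y'_i))^{1/2}$. Integrate using \eqref{g2}.

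For (iii), let $n_Q$ be the number of points in a square $Q$ of side $\sqrt\nu$. Then $\E\binom{n_Q}k\le(\E n_Q)^k$ and $\E n_Q\lesssim\Lambda$. So $\E(1+c/\Lambda)^{n_Q}-1\lesssim\E n_Q$. Apply Markov's inequality and sum over a grid of squares.
\end{proof}

We say that $K$ has \emph{bounded marginals} if $\sup_x\int K(x,y)\dd y\lesssim1$.

\begin{lemma}\label{poisson}
Let $0\le K\lesssim\nu^{\xi/4-2}$ be symmetric, supported in $B_{3L}^2$, with bounded marginals. Let $|n|\lesssim\Lambda\ind_{B_{3L}}$. Then $F=\Sigma_K(\Pi)+\ang{n,\rho_\Pi}$ satisfies $\|F-\E[F|\phi_\nu]\|_k\lesssim k^4\nu^{\xi/10}$ for all even $k$.
\end{lemma}
\begin{proof}
By the Mecke formula \cite{LP}, the $k$th conditional central moment of $\Sigma_K(\Pi)$ is a sum over at most $(2k)^{2k}$ multigraphs with $k$ edges, none of them isolated. Each edge carries $\nu^2K/2$, and each vertex is integrated against $|\phi_\nu|^2/\nu$. The product of the factors $|\phi_\nu|^2$ has expectation at most $(2k)!\,(C\Lambda)^{2k}$.

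In a component with $l\ge2$ edges, choose a spanning tree. Its first edge gives $O(L^2)$, every further tree edge gives $O(\nu)$, and every other edge gives $O(\nu^{\xi/4})$. The component therefore contributes at most $(CL^2\nu^{\xi/4})^{l/2}$, and the norm is $O(k^4\Lambda^2L\nu^{\xi/8})$. For the linear term, the sum runs over partitions without singletons, and a block of size $l$ gives $O(L^2\Lambda(C\nu\Lambda)^{l-1})$.
\end{proof}

\begin{lemma}\label{first}
Let $\M$ be admissible. Let $K\ge0$ be symmetric with bounded marginals, and supported in $\{|x|\ge R\}$ for some $R\ge0$. Suppose that $K\le\nu^{-10}$ or $K\le\fv$. Then
\[
0\le\int\Sigma_K(X_t)\dd\M-|\M|e_K\lesssim\Lambda^C\bigl(\ang R^{2-\theta}+\nu+\Upsilon(t)\bigr),
\]
where $\Upsilon\ge0$ has time average $O(\nu^{1-a})$.
\end{lemma}
\begin{proof}
By time reversal we may assume $t\le\nu/2$. In Wick's rule, the terms in which the two marked points $y,y'$ are joined only to themselves and each other sum to $|\M|e_K$. Every other term contains a line $g_t$ from some $x_i$ and a line $g_{\nu-t}$ to some $\tilde x_j$. For free ends these integrate to $O(1)$ and $O(\ang y^{-\theta})$, which gives $\ang R^{2-\theta}$.

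For pinned ends, all lines except those from an $x_i$ to a marked point are $O(\Lambda)$, and $\int_{|y|\ge R}g_t(x_i,y)\dd y\lesssim\nu+\ang R^{-\theta}$. If there are two such lines, write $g_t=\nu p_t+g_{t+\nu}$. The only term not covered by these bounds is at most
\[
\Upsilon(t)=\nu^2\iint K(y,y')\psi_t(y-x_i)\psi_t(y'-x_j)\dd y\,\dd y',\qquad i\neq j.
\]
If $K\le\fv$, its time average is $O(\nu+\nu\ell(x_i-x_j))$. If $K\le\nu^{-10}$, then $\Upsilon(t)\lesssim\min(\nu^2/t,\nu^{-8})$, whose average is $O(\nu\Lambda)$.
\end{proof}

\section{Scattering and the effective interaction}\label{sec:scat}

In this section we assume (Dil).

\subsection{Two-body identities}
The difference $Z$ of two independent Brownian bridges is a bridge with generator $\Delta$. Suppose it runs from $z$ to $z'$ in time $t\le1/2$, and put $P=y-z$ and $P'=z'-y$. Integrating the Gaussian density of $Z_s$ over $s$, with $\mathrm K_0$ the Bessel function, gives
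\begin{equation}\label{bessel}
\begin{split}
\E\int_0^t\nu\fv(Z_s)\dd s&=\frac\nu{2\pi}\int\fv(y)\,\ee^{P\cdot P'/2t}\,\mathrm K_0\Bigl(\frac{|P||P'|}{2t}\Bigr)\dd y\\
&=\frac\nu{2\pi}\int\fv(y)\log_+\frac{2t}{|P||P'|}\,\dd y+O(\nu).
\end{split}
\end{equation}
The Green function of the unit disc gives
\begin{equation}\label{f}
1-f(z)=\frac\nu{2\pi}\int\fv(y)\log\frac1{|y-z|}\,\dd y+O(\nu)\qquad(|z|\le1/2).
\end{equation}
Since $f\ge0$, we have $\nu\ell\lesssim1$ everywhere. Hence
\begin{equation}\label{khas}
\E\int_0^t\nu\fv(Z_s)\dd s\lesssim\nu\bigl(1+\ell(z)+\ell(z')\bigr)\lesssim1 .
\end{equation}

Now take $n$ paths on $[0,t]$. For each pair $e$ let $Z^e$ be their difference, and set
\[
A_e[r,s]=\int_r^sw(Z^e),\qquad B_e[r,s]=\int_r^s\nu\fv(Z^e),\qquad A=\sum_eA_e,\qquad B=\sum_eB_e .
\]
Let $N_e(\dd r)=w(Z^e_r)\ee^{-A[0,r]}\dd r$. Then $1=\ee^{-A[0,s]}+\sum_eN_e([0,s])$. Inserting this into the integral defining $B$, and using $\nu\fv=wf$, we find
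\begin{equation}\label{ident}
1-\ee^{-A[0,t]}=\sum_eN_e([0,t]),\qquad B[0,t]=\sum_e\int_0^tN_e(\dd r)\bigl(f(Z^e_r)+B[r,t]\bigr).
\end{equation}
For two independent bridges, \eqref{khas}, \eqref{ident} and the Markov property give $\E(1-\ee^{-A})\gtrsim\E B$. By the first line of \eqref{bessel}, therefore,
\begin{equation}\label{hit}
\E(1-\ee^{-A[0,t]})\gtrsim\nu\qquad\text{whenever }\eps,|z|,|z'|\lesssim\sqrt t .
\end{equation}

\subsection{A priori bounds}
Let $\cA$ consist of the open paths and the loops of duration larger than $\Lambda^{-2}$. Let $T(\cA)$ be their total duration and $I(\cA)$ their interaction. By \eqref{tr}, these loops have $\mu$-measure $O(\Lambda^4)$. In the next two lemmas $\M$ need not be admissible.

\begin{lemma}\label{stab}
For every fixed $C_1$ we have $\int\ee^{-I(\cA)+C_1\Lambda T(\cA)}\dd\M\le\exp(\nu^{-a/5})$.
\end{lemma}
\begin{proof}
Put $b=a/10$ and $T=T(\cA)$. The region $T\le\nu^{-b}$ contributes at most $|\M|\exp(C_1\Lambda\nu^{-b})$, so assume $T>\nu^{-b}$. Cut $\cA$ into $k=T/s$ pieces of duration $s=\nu/M_1$, where $M_1=\lceil\nu^{-b/2}\rceil$. Call a piece \emph{wild} if its diameter exceeds $C_2\sqrt s$. Here $C_2$ is chosen so that this has probability at most $\ee^{-24}$ for Brownian motion. Call a piece \emph{high} if $U>\Theta:=\nu^{-b/4}$ at its starting point. One of three cases occurs.

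\emph{Case 1: the number $k_w$ of wild pieces is at least $k/4$.} The integrand is at most $\ee^k\le\ee^{12k_w-2k}$, which factorises over the paths. For one path of duration $T'=k's$, we have $\int\ee^{24k_w}\dd\mathbb W^{T'}_{x,y}\lesssim s^{-1}\ee^{2k'}$, by bounding the last heat kernel by its supremum. Cauchy--Schwarz then gives
\[
\int\ee^{12k_w-2k'}\dd\mathbf W^{T'}_{x,y}\lesssim s^{-1/2}\ee^{-k'}p_{T'}(x,y)^{1/2}.
\]
Each open path thus contributes at most $\nu^{-C}$. Loops in $\cA$ have $k'\ge\Lambda^{-2}/s$, so their total weight is at most $1$. By the Poisson exponential formula, this case contributes at most $\nu^{-C}$.

\emph{Case 2: at least $k/4$ pieces are high and not wild.} By \eqref{temp}, $U\gtrsim\Theta^{2/3}$ along such pieces, so $C_1\Lambda T\le\frac12\int_\cA U$. This case is bounded by the total weight of $\cA$ with $U$ replaced by $U/2$, which is at most $\exp(C\Lambda^4)$.

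\emph{Case 3: at least $k/2$ pieces are not high and have displacement at most $C_2\sqrt s$.} This event depends only on the endpoints of the pieces, on which we condition. The pieces in question start in a set covered by $O(\Theta/s)$ squares of side $\sqrt s$. In each of the $M_1$ time slices, pair up pieces starting in the same square. At most $O(M_1\Theta/s)=o(k)$ pieces remain unpaired, because $k\ge M_1\nu^{-1-b}$. So we obtain at least $k/8$ disjoint pairs, and they are independent.

Within distance $1$ of the starting points we have $sU\lesssim s\Theta^{3/2}\to0$. Up to a negligible event, the law of each piece therefore dominates half the law of a Brownian bridge. By \eqref{hit}, the conditional expectation of $\ee^{-I(\cA)}$ is at most
\[
(1-c\nu)^{k/8}\le\ee^{-cM_1T/8}\le\ee^{-C_1\Lambda T}.
\]
This case contributes at most $|\M|$.
\end{proof}

An event is \emph{increasing} if it is preserved by adding loops. Let $\M'$ be $\M$ with an independent copy of $\cL$ added to the configuration.

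\begin{lemma}\label{apriori}
We have $\cZ<\infty$, and every increasing event $B$ satisfies
\[
\int_B\ee^{-W}\dd\M\le\cZ\exp(\nu^{-a/4})\,\M'(B)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\cL_s$ denote the loops not in $\cA$, and let $Z_s=\E\,\ee^{-W(\cL_s)}<\infty$. Restricting to configurations with no long loops gives $\cZ\ge\ee^{-C\Lambda^4}Z_s$. Since $w\ge0$ and $|m|\lesssim\Lambda$,
\[
\ee^{-W}\le\ee^{-I(\cA)+C\Lambda T(\cA)}\,\ee^{-W(\cL_s)} .
\]
With Lemma \ref{stab}, this shows that $\cZ<\infty$.

The factor $\ee^{\ang{m,\rho}}$ in $\ee^{-W(\cL_s)}$ multiplies the intensity of a short loop by $\ee^{\int m}\le2$. The remaining factor $\ee^{-I(\cL_s)}$ is decreasing. The Harris--FKG inequality \cite[Theorem 20.4]{LP} says that increasing functions of a Poisson process are positively correlated. Hence $\ee^{-W(\cL_s)}\dd\P/Z_s$ is stochastically dominated by the union of two independent copies of $\cL_s$. Thus
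\[
\int_B\ee^{-W}\dd\M\le Z_s\int_B\ee^{-I(\cA)+C\Lambda T(\cA)}\dd\M',
\]
where $\cA$ refers to the original configuration. Conclude by Cauchy--Schwarz and Lemma \ref{stab}.
\end{proof}

\subsection{The skeleton}
Let $M=\lceil\nu^{\xi/2-1}\rceil$ and $\tau=\nu/M$. Then $\tau^{1/3}\le\nu^{1/2+1/(3\theta)}\le\nu^{1/2+\alpha}$. Cut the legs at the times in $\tau\Z$ into \emph{steps}, and let $\cG$ be generated by the positions of all paths at these times. Given $\cG$, the steps are independent Brownian bridges weighted by $\ee^{-\int U}$. We write $\ol F$ for the conditional expectation of $F$ given $\cG$. Let $\mathsf G\in\cG$ be the event on which the following conditions hold.
\begin{enumerate}[label=(G\arabic*)]
\item Every step has displacement at most $\tau^{1/3}/2$ and starts at a point where $U\le\nu^{-1-3a}$.
\item At all times in $\tau\Z$, every ball of radius $\sqrt\nu$ contains at most $\nu^{-a}$ particles.
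\item At all times in $\tau\Z\cap[0,\nu]$, we have $\ell(\omega_i-\omega_j)\le\nu^{-a}$ for all $i\ne j$.
\end{enumerate}
The event $\mathsf G^c$ is increasing. On $\mathsf G$ we have $N\lesssim\nu^{-2-4a}$, by (G1), (G2) and $U\gtrsim\ang x^2$.

\begin{lemma}\label{good}
For admissible $\M$ we have $\M(\mathsf G^c)\le\M'(\mathsf G^c)\lesssim\exp(-\nu^{-a/2})$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{paths} with $R=\nu^{-a/2}$ and $s\in\{\tau,\nu\}$. Outside the exceptional event, each leg has diameter at most $\nu^{1/2-a/2}$ and visits a point where $U\le\nu^{-1-a}$. By \eqref{temp}, $U\lesssim\nu^{-1-2a}$ along the leg, and (G1) holds. Condition (G2) follows from Lemma \ref{cox}.

For (G3), a pair of endpoints of open paths is covered by admissibility, together with \eqref{irr} for free ends. In any other pair, one point has two neighbours on its path, at time distance $\tau$. Condition on all other skeleton points. When (G1) holds, $\tau U$ is small near these neighbours, so the conditional density of the point is $O(1/\tau)$. Now use \eqref{irr} and a union bound over the pairs.
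\end{proof}

\begin{prop}\label{cluster}
Let $\eta=\nu^{1-\xi/2-5a}$. On $\mathsf G$,
\[
\log\ol{\ee^{-I+\ang{m,\rho}}}=-(1+O(\eta))\,\ol{I_\fv}+\ang{m,\ol\rho}+O(\nu^c).
\]
\end{prop}
\begin{proof}
The $M$ time slices are conditionally independent, so we consider the slice $[0,\tau]$. There are polynomially many slices and pairs, so negligible errors may be summed over them.

\emph{Step 1: removing the potential.} Let $\E^0$ refer to unweighted bridges with the given endpoints. Call a step \emph{tame} if $|\omega(s)-\omega(0)|\le s^{1/3}$ and $|\omega(s)-\omega(\tau)|\le(\tau-s)^{1/3}$ for all $s$. By (G1), this fails with negligible probability. By \eqref{temp}, $\tau(U+|m|)\lesssim\nu^{2a}\eta$ along tame steps. So the conditional law of a step, with or without the extra weight $\ee^{\int m}$, has density $1+O(\nu^{2a}\eta)$ with respect to the unweighted bridge on tame steps. This density is at most $3$ everywhere. By \eqref{khas} and the Markov property, $\E^0B_e^2\lesssim1$. Hence, up to negligible errors,
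\begin{equation}\label{tilt}
\ol{B_e}=(1+O(\eta))\,\E^0B_e .
\end{equation}
Since $|\int m|\lesssim\tau\Lambda$ on each step, $\log\ol{\ee^{\ang{m,\rho}}}=\ang{m,\ol\rho}+O(NM\tau^2\Lambda^2)$, and this error is $O(\nu^c)$. It remains to compute the expectation of $\ee^{-I}$ under the law with the extra weight.

\emph{Step 2: clusters.} Join two steps if they start within distance $\eps+2\tau^{1/3}\le3\nu^{1/2+\alpha}$ of each other. By (G2) and $a<\alpha$, each connected component has $n\le\nu^{-a}$ steps. Tame steps in different components do not interact. For an upper bound, drop the interactions between components. For a lower bound, require all steps to be tame. In both cases the expectation factorises over the components.

Let $u=1-\ee^{-A[0,\tau]}$ and $B=B[0,\tau]$ for one component. By Step 1, its factor is $1-(1+O(\eta))\E^0u$, up to a negligible error. By \eqref{khas} and (G3), $\E^0B\lesssim n^2\nu^{1-a}\le\eta$. In view of \eqref{tilt}, it suffices to prove that
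\begin{equation}\label{goal}
|\E^0B-\E^0u|\lesssim n^4\nu^{1-a}\,\E^0u+\text{negligible}.
\end{equation}

\emph{Step 3: proof of \eqref{goal}.} Let $b_e(r)$ be the conditional expectation of $B_e[r,\tau]$ given the paths up to time $r$. By \eqref{ident},
\[
\E^0B-\E^0u=\sum_e\E^0\int N_e(\dd r)\Bigl(f(Z^e_r)-1+b_e(r)+\sum_{e'\ne e}b_{e'}(r)\Bigr).
\]
The integrand is $O(n^2)$, and $\sum_eN_e$ has mass at most $1$. So we may assume that all steps are tame.

We use the following elementary fact. If $t,|P|\le1$ and $|P+P'|\le2t^{1/3}$, then
\[
\Bigl|\log_+\frac{2t}{|P||P'|}-\log\frac1{|P|}\Bigr|\lesssim1+\log_+\frac1{|P'|}.
\]
Indeed, if $|P'|\le4t^{1/3}$, the left-hand side is at most $|\log(2t/|P'|)|$, and $|P'|^2/32\le2t/|P'|\le2/|P'|$. Otherwise $|P|\ge|P'|/2$; then the first logarithm vanishes and the second is at most $\log(2/|P'|)$.

On the support of $N_e$ we have $|Z_r^e|\le\eps$. Apply the fact with $t=\tau-r$ to \eqref{bessel} and \eqref{f}. This gives
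\[
|f(Z^e_r)-1+b_e(r)|\lesssim\nu(1+\ell(Z^e_\tau))\lesssim\nu^{1-a}.
\]

For $e'\ne e$, \eqref{khas} gives $b_{e'}(r)\lesssim\nu^{1-a}+\nu\ell(Z^{e'}_r)$. Bound $N_e(\dd r)$ by $w(Z^e_r)\ee^{-A_e[0,r]}\dd r$. This measure depends only on the two steps in $e$, and its expected mass is at most $\E^0u$. Choose $k\in e'\setminus e$. Let $s=\min(r,\tau-r)$, and let $z$ be the value of $Z^{e'}$ at the end of $[0,\tau]$ closest to $r$. Fix $y$, and consider $\log_+|Z^{e'}_r-y|^{-1}$.
\begin{itemize}
\item If $|z-y|\ge4s^{1/3}$, tameness bounds it by $\log_+(2/|z-y|)$.
\item Otherwise, integrate over $\omega_k(r)$, which is an independent Gaussian of variance at least $s/2\gtrsim|z-y|^3$. The result is $O(1+\log_+|z-y|^{-1})$.
\end{itemize}
Integrating against $\fv(y)\dd y$ and using (G3), we see that each pair $(e,e')$ contributes $O(\nu^{1-a}\E^0u)$. This proves \eqref{goal}.
\end{proof}

\section{Proof of Proposition \ref{propQ}}\label{sec:quant}

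Let $\M$ be admissible. We split the interaction and the counterterm as
\[
K_\inn(x,y)=\chi(x)\fv(x-y)\chi(y),\qquad K_\out=\fv-K_\inn,\qquad m_\inn=m_{K_\inn},\qquad m_\out=m-m_\inn .
\]
Then $0\le m_\inn\lesssim\Lambda\chi$ and $|m_\out|\lesssim\Lambda\ind_{|x|\ge L-1}+\nu^\alpha$.

In case (Dil) we smooth the two kernels, using the parameters
\[
\begin{aligned}
s_\inn&=\nu^{1-\xi/8},& d_\inn&=\tau\nu^{\xi/8},&\eta_\inn&=\nu^{\xi/20},\\
s_\out&=\nu^4,& d_\out&=\nu^4,&\eta_\out&=\nu^{1-\xi/2-6a}.
\end{aligned}
\]
For $\sharp\in\{\inn,\out\}$ let $K'_\sharp=K_\sharp*(\beta_{s_\sharp}\otimes\beta_{s_\sharp})$ and $\cT_\sharp=\{t\in[0,\nu]:\dist(t,\tau\Z)\ge d_\sharp\}$. In case (Soft) let $K'_\sharp=K_\sharp$, $\cT_\sharp=[0,\nu]$ and $\eta_\sharp=0$; let $\cG$ be the full $\sigma$-algebra, and let $\mathsf G$ be the whole space. In both cases $K'_\inn\lesssim\nu^{\xi/4-2}$, $K'_\out\le\nu^{-10}$, and both kernels have bounded marginals. Define
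\begin{gather*}
J_\sharp=\int_{\cT_\sharp}\Sigma_{K'_\sharp}(X_t)\frac{\dd t}\nu,\qquad
\cE=\sum_\sharp\int_{[0,\nu]\setminus\cT_\sharp}\Sigma_{K_\sharp}(X_t)\frac{\dd t}\nu,\\
D^\pm_\sharp=(1\pm\eta_\sharp)J_\sharp-\ang{m_\sharp,\rho-\varrho}-e_{K_\sharp}.
\end{gather*}

\begin{lemma}\label{sandwich}
On $\mathsf G$,
\[
\exp\bigl(-\ol{D^+_\inn}-\ol{D^+_\out}-2\ol\cE-\nu^c\bigr)\le\ol{\ee^{-W}}\le\exp\bigl(-\ol{D^-_\inn}-\ol{D^-_\out}+\nu^c\bigr).
\]
\end{lemma}
\begin{proof}
In case (Soft) we have $W=D^\pm_\inn+D^\pm_\out$. Assume (Dil). Under $\E^0$, the position of a step at a time in $\cT_\sharp$ is Gaussian with variance $\sigma\ge d_\sharp/2$. On $\{|x|\le\nu^{-a}\sqrt\sigma\}$ we have
\[
\psi_\sigma*\beta_{s_\sharp}=\bigl(1+O(\nu^{-a}s_\sharp/\sqrt{d_\sharp})\bigr)\psi_\sigma=(1+o(\eta_\sharp))\psi_\sigma .
\]
Outside this ball, both functions are negligible in $L^1\cap L^\infty$. Pass between $\E^0$ and the conditional law as in \eqref{tilt}, and note that $\eta=o(\eta_\sharp)$. We obtain $\ol{I_\fv}=\sum_\sharp(1+o(\eta_\sharp))\ol{J_\sharp}+\ol\cE$, up to a negligible error. Now apply Proposition \ref{cluster} and use $\cE\ge0$.
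\end{proof}

The effect of the smoothing on the field is small. Indeed, $\int\E|\phi_\nu(x+z)-\phi_\nu(x)|^2\dd x\le2|z|^2\Tr hG_\nu$. Let $\Omega_\inn=B_{3L}$ and $\Omega_\out=\R^2$. H\"older's inequality and \eqref{tr} give, in case (Dil),
\begin{equation}\label{smooth}
\Bigl\|\iint(K'_\sharp-K_\sharp)|\phi_\nu(x)|^2|\phi_\nu(y)|^2\Bigr\|_2\lesssim s_\sharp\,\Lambda\,(\Tr hG_\nu)^{1/2}\Bigl(\int_{\Omega_\sharp}\varrho\Bigr)^{1/2}\lesssim\nu^{\xi/4}.
\end{equation}

\subsection{The inner region}
For a configuration $Y$ set
\begin{align*}
\cW_\inn(Y)&=\Sigma_{K'_\inn}(Y)-\ang{m_\inn,\rho_Y-\varrho}-e_{K_\inn},\\
\cW_*(Y)&=\Sigma_{K_*}(Y)-\ang{\beta_\delta*m_{K_*},\rho_Y-\varrho}-e_{K_*}.
\end{align*}
Let $\Xi=\exp(\nu^{-6\alpha})$ and $F(Y)=\min(\ee^{-\cW_*(Y)},\Xi)$.

\begin{lemma}\label{inner}
There is $c_1>0$, depending only on $\theta$, such that the following holds if $6\alpha<c_1$.
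\begin{enumerate}[label=(\roman*)]
\item On $\mathsf G$ we have $\exp(-\ol{D^\pm_\inn})\le\Xi$.
\item There is $\mathsf B\in\cG$ with $\M(\mathsf B)\lesssim\exp(-\nu^{-c_1})$, outside which $|\ol{D^\pm_\inn}-\cW_*(X)|\le\nu^{c_1}$.
\item $\int F(X)\dd\M=\E[\Phi\,\ee^{-\cW}]+O(\nu^c)$, and $\int F(X)^q\dd\M\lesssim\Lambda^p$ for every $q\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $e_{K_\inn}\lesssim L^2\Lambda^2$. In case (Dil), (G1) and (G2) give $\ang{m_\inn,\ol\rho}\lesssim\Lambda L^2\nu^{-a}$, which suffices. In case (Soft), let $S=\ang{\chi,\rho_{X_t}}$ and divide $B_{2L}$ into squares of diameter $c\eps$. Cauchy--Schwarz gives
\[
\Sigma_{K_\inn}(X_t)-\ang{m_\inn,\rho_{X_t}}\ge cS^2/L^2-C(\Lambda+\nu/\eps^2)S\ge-CL^2\Lambda^2\nu^{-4\alpha}.
\]

(ii) In this part, the exponents $c$, including those in negligible terms, depend only on $\theta$. We first claim that, for even $k$,
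\begin{equation}\label{conc}
\|\cW_\inn(\Pi)-\cW\|_k+\|\cW_*(\Pi)-\cW\|_k\lesssim k^4\nu^c .
\end{equation}
By Lemma \ref{poisson} and hypercontractivity, it suffices to compare the conditional expectations given $\phi_\nu$ with $\cW$ in $L^2$. By \eqref{smooth}, that of $\cW_\inn(\Pi)$ is within $O(\nu^c)$ of $W_{K_\inn}$. The latter equals $\cW$ if $\eps\ge\delta$, and is otherwise within $O(\delta^c)$ of $\cW$ by Lemma \ref{L2}. That of $\cW_*(\Pi)$ differs from $\cW$ by $\int m_{K_*}(\beta_\delta*\wick{|\phi_\nu|^2}-\wick{|\phi_\nu|^2})$. This is $O(\Lambda\delta^c)$ by \eqref{mono} and Lemma \ref{cov}, which proves \eqref{conc}. Similarly, $\|\Sigma_{K'_\inn}(\Pi)\|_k\lesssim k^4L^2\Lambda^2$.

Fix $t\in(0,\nu)$. Apply Markov's inequality with $k$ a small power of $\nu^{-1}$, and then Lemma \ref{cox}(ii) and (iii). Outside a set of negligible $\M$-measure, the configuration $Y=X_t'$ satisfies
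\begin{equation}\label{three}
|\cW_\inn(Y)-\cW_*(Y)|\lesssim\nu^c,\qquad\Sigma_{K'_\inn}(Y)\lesssim\nu^{-\xi/40},\qquad\sup_x|Y\cap(x+B_{\sqrt\nu})|\lesssim\nu^{-\xi/8}.
\end{equation}
By the last bound, adding a point changes $\Sigma_{K'_\inn}$, $\cW_\inn$ and $\cW_*$ by $O(\nu^{\xi/8})$. So \eqref{three} also holds for $Y=X_t$.

By Lemma \ref{paths}, we may also assume that all legs have diameter at most $\nu^{2/5}$. The functions $K_*$ and $\beta_\delta*m_{K_*}$ are $O(\delta^{-3})$-Lipschitz, and $\rho_{X_t}(B_{3L})\lesssim L^2\nu^{-\xi/8}$. Moving the particles back to time $0$ and removing $p$ of them therefore gives
\[
|\cW_*(X_t)-\cW_*(X)|\lesssim\nu^{2/5}\delta^{-3}L^4\nu^{-\xi/4}\le\nu^{1/25}.
\]

Now $D^\pm_\inn$ is the time average of $\cW_\inn(X_t)+((1\pm\eta_\inn)\ind_{\cT_\inn}(t)-1)\Sigma_{K'_\inn}(X_t)$. The absolute value of the coefficient in the second term has time average $O(\nu^{\xi/20})$. On the exceptional sets, all quantities are at most $\nu^{-C}(1+N)^2$. By Fubini and Cauchy--Schwarz,
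\[
\int\bigl(|D^\pm_\inn-\cW_*(X)|-\nu^c\bigr)_+\dd\M
\]
is negligible. Since $X$ is $\cG$-measurable, (ii) follows from Jensen's and Markov's inequalities.

(iii) By \eqref{conc}, $|\cW_*(\Pi)-\cW|\le\nu^{c_1}$ outside an event of probability $O(\exp(-\nu^{-c_1}))$, after decreasing $c_1$ if necessary. On that event use $F\le\Xi$ and $6\alpha<c_1$. Moreover, $(\ee^{-\cW}-\Xi)_+\le\Xi^{-1}\ee^{-2\cW}$. With Lemma \ref{nelson} we get $\|F(\Pi)-\ee^{-\cW}\|_q\lesssim\nu^c$ for every $q$. Conclude by Lemma \ref{cox}(i).
\end{proof}

\subsection{The outer region}

\begin{lemma}\label{outer}
For every $q\ge1$ we have $\|\exp(-\ol{D^\pm_\out})-1\|_{L^q(\M)}+\int\cE\,\dd\M\lesssim\nu^c$.
\end{lemma}
\begin{proof}
Write $J=(1\pm\eta_\out)J_\out$, $D=D^\pm_\out$ and $K=K'_\out$. Until Step 4 there are no open paths.

\emph{Step 1: mean and variance.} We have $e_{K_\out}\lesssim\Lambda\nu^{\xi-1}$, and $\cT_\out$ omits a fraction $O(\nu^2)$ of the times. With \eqref{smooth}, this gives $|\E D|=|\E J-e_{K_\out}|\lesssim\nu^c$.

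Consider the covariance of $\Sigma_K(X_t)$ and $\Sigma_K(X_{t+s})$, where by symmetry $0<s\le\nu/2$. Call the marked points $x,x'$ and $y,y'$. Each term in Wick's rule has one or two forward lines $g_s$, and as many backward lines $g_{\nu-s}$. By the symmetry of $K$, we may assume that a forward line joins $x$ to $y$. Since $|x-x'|\le2$, one backward line is $O(\Lambda(1+\nu\ang x^\theta)^{-1})$ by \eqref{g2}. The other lines that are not forward lines are $O(\Lambda)$.

The integral over $y'$ is $O(1)$ if there is no second forward line, and otherwise $O(\Lambda+\min(\nu/s,\nu^{-10}))$. The integral over $y$ is then $O(\nu+\ang x^{-\theta})$, and that over $x'$ is $O(1)$. Since $(\nu+\ang x^{-\theta})/(1+\nu\ang x^\theta)=\ang x^{-\theta}$, we are left with $\int_{|x|\ge L-2}\ang x^{-\theta}\dd x$. Averaging over the two times yields
\[
\Var J\lesssim\Lambda^4L^{2-\theta}\lesssim\nu^c .
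\]

\emph{Step 2: lower tail of $J$.} We use the argument behind Janson's inequality \cite{Jan}. Write $J=\sum_{\omega\in\cL}J_1(\omega)+\frac12\sum_{\omega\ne\omega'\in\cL}J_2(\omega,\omega')$ with $J_1,J_2\ge0$. By the Mecke formula, $\E[J\ee^{-qJ}]$ is an integral of $\E\,\ee^{-qJ(\cL\cup\mathcal S)}$ over sets $\mathcal S$ of one or two loops, weighted by $J_1$ or $J_2/2$. Both $J$ and $J^{\mathcal S}=J(\cL\cup\mathcal S)-J(\cL)$ are increasing in $\cL$. By the Harris--FKG inequality,
\[
\E\,\ee^{-qJ(\cL\cup\mathcal S)}\ge\E\,\ee^{-qJ}\,(1-q\,\E J^{\mathcal S}).
\]
The weighted integral of $1$ is $\E J$, and that of $\E J^{\mathcal S}$ is $\Var J$, again by the Mecke formula. Hence $-\partial_q\log\E\,\ee^{-qJ}\ge\E J-q\Var J$, and
\[
\log\E\,\ee^{-q(J-\E J)}\le\tfrac12q^2\Var J\qquad(q\ge0).
\]

\emph{Step 3: the counterterm.} For a path $\omega$ let $\mathsf m(\omega)=\int m_\out(\omega(t))\dd t$. For fixed real $q$ we have $|qm_\out|\le U/2$ when $\nu$ is small, and
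\[
\log\E\,\ee^{q\ang{m_\out,\rho-\varrho}}=\int(\ee^{q\mathsf m}-1-q\mathsf m)\dd\mu\le q^2\int\mathsf m^2\ee^{|q\mathsf m|}\dd\mu .
\]
The last integral is at most the variance of $\ang{m_\out,\rho}$ for the potential $U/2$. As in Step 1, this is $O(\Lambda^2\int|m_\out|\ang x^{-\theta})=O(\nu^c)$. Steps 1--3 give $\E|D|\lesssim\nu^c$ and $\E\,\ee^{-qD}\lesssim1$ for all $q\ge0$.

\emph{Step 4: open paths.} Adding open paths increases $J$. It also multiplies $\ee^{-qD}$ by one factor $\ee^{q\mathsf m}\le\ee^{\frac12\int U}$ per path. Hence $\int\ee^{-qD}\dd\M\lesssim\Lambda^p$. The increase of $J$ has integral $O(\nu^c)$ by Lemma \ref{first} with $R=L-2$. The integral of $|\mathsf m|$ over an open path is bounded by the time average of $\int g_t(x,y)|m_\out(y)|g_{\nu-t}(y,\tilde x)\dd y$, integrated over $x,\tilde x$ for free ends. This is $O(\nu^c)$ by \eqref{g1} and \eqref{g2}. So $\int|D|\dd\M\lesssim\nu^c$.

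By Jensen's inequality, both bounds hold for $\ol D$ as well. The first claim now follows from $|\ee^{-x}-1|\lesssim\min(1,|x|)(1+\ee^{-x})$ and Cauchy--Schwarz. Finally, Lemma \ref{first} with $R=0$ gives
\[
\int\cE\,\dd\M\lesssim\Lambda^C\bigl(\nu^{\xi/8}L^2+\nu^2\nu^{\xi-1}+\nu^{1-a}\bigr)\lesssim\nu^c .\qedhere
\]
\end{proof}

\subsection{Conclusion}
By Lemma \ref{inner}(i) and (ii), on $\mathsf G\setminus\mathsf B$ we have $\exp(-\ol{D^\pm_\inn})=(1+O(\nu^c))F(X)$. The set $\mathsf G\cap\mathsf B$ contributes at most $\Xi\,\Lambda^C\M(\mathsf B)^{1/2}$ to the integral of the upper bound in Lemma \ref{sandwich}, and this is negligible. Lemmas \ref{good}, \ref{sandwich}, \ref{inner} and \ref{outer}, with H\"older's inequality, therefore give
\[
\int_{\mathsf G}\ee^{-W}\dd\M=\int F(X)\dd\M+O(\nu^c)=\E[\Phi\,\ee^{-\cW}]+O(\nu^c).
\]
By Lemmas \ref{apriori} and \ref{good}, the integral over $\mathsf G^c$ is $\cZ$ times a negligible quantity. Taking $p=0$ shows that $\cZ\lesssim1$. Together with \eqref{gin}, this proves \eqref{Q} and its integrated form.

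Irregular points occur only in case (Dil). There, Lemma \ref{apriori} applied to the whole space and \eqref{wickG} give
\[
|\nu^p\wh\Gamma_p(\bx,\tx)|\lesssim\Lambda^p\exp(\nu^{-a/4})\,|\M_{\bx,\tx}|^{1/2}.
\]
By \eqref{irr} and \eqref{g2}, the integral of $|\M_{\bx,\tx}|$ over the irregular points is $O(\exp(-c\nu^{-a}))$. Since $|\M_{\bx,\tx}|\lesssim\Lambda^p$, the last claim of Proposition \ref{propQ} follows.\qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

After rescaling $\eps$ we may assume that $v$ is supported in $B_1$. Also $v(0)>0$, since $v$ is of positive type. Choose $\alpha\le\alpha_0$ with $\alpha<1/2-\eta$, so that (Soft) holds. Normal ordering shows that \eqref{Hsrc} equals \eqref{H} plus a constant $\mathfrak c$, with $w=\nu v^\eps$ and
\begin{align*}
m(x)-m_\fv(x)&=\int v^\eps(x-y)(G-G_\nu)(x,y)\dd y-\frac\nu2v^\eps(0),\\
\mathfrak c&=\frac\nu2v^\eps(0)\Tr G_\nu-\frac12\iint v^\eps(x-y)\bigl(G(x,y)^2-G_\nu(x,y)^2\bigr)\dd x\,\dd y .
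\end{align*}
As operators, $0\le G-G_\nu\lesssim(h+\nu^{-1})^{-1}$. Hence
\[
\|(G-G_\nu)(x,\cdot)\|_2^2\lesssim(h+\nu^{-1})^{-2}(x,x)\lesssim\nu .
\]
By Cauchy--Schwarz, $|m-m_\fv|\lesssim\sqrt\nu/\eps$, which is at most $\nu^\alpha$ for small $\nu$. The constant $\mathfrak c$ does not affect $\Gamma_p$, so Theorem \ref{main} gives the first claim.

Since $v$ is of positive type, $\iint v^\eps(x-y)A(x,y)B(x,y)$ is nonnegative and monotone in the positive operators $A$ and $B$. Take $A=G-G_\nu$ and $B=G+G_\nu\le2G$. Using \eqref{tr}, we get
\[
|\mathfrak c|\lesssim\eps^{-2}\Bigl(\nu\Tr G_\nu+\Tr\bigl((h+\nu^{-1})^{-1}h^{-1}\bigr)\Bigr)\lesssim\eps^{-2}\nu^{1-2/\theta}.
\]
This tends to zero if $\eta<1/2-1/\theta$, which gives the second claim.\qed

\begin{thebibliography}{99}\small
\bibitem{CKRT} C.~Caraci, A.~Knowles, A.~Ranallo, P.~Torres Giesteira, \emph{The Euclidean $\phi^4_2$ theory as a limit of an inhomogeneous Bose gas}, arXiv:2603.12241.
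\bibitem{DNR} A.~Deuchert, M.~Napi\'orkowski, B.~Ruba, \emph{Random field approximation and local counting statistics for the weakly interacting thermal Bose gas}, arXiv:2609.12804.
\bibitem{FKSS22} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{The mean-field limit of quantum Bose gases at positive temperature}, J. Amer. Math. Soc. 35 (2022).
\bibitem{FKSS23} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{Interacting loop ensembles and Bose gases}, arXiv:2012.05110.
\bibitem{FKSS25} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas}, arXiv:2201.07632.
\bibitem{Gin} J.~Ginibre, \emph{Some applications of functional integration in statistical mechanics}, in: Statistical Mechanics and Quantum Field Theory (Les Houches 1970), Gordon and Breach, 1971.
\bibitem{GRS} F.~Guerra, L.~Rosen, B.~Simon, \emph{The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics}, Ann. of Math. 101 (1975).
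\bibitem{Jan} S.~Janson, \emph{Poisson approximation for large deviations}, Random Structures Algorithms 1 (1990).
\bibitem{JR} L.~Jougla, N.~Rougerie, \emph{$\Phi^4_2$ theory limit of a many-body bosonic free energy}, arXiv:2512.10704.
\bibitem{LP} G.~Last, M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{LNR15} M.~Lewin, P.~T.~Nam, N.~Rougerie, \emph{Derivation of nonlinear Gibbs measures from many-body quantum mechanics}, J. \'Ec. polytech. Math. 2 (2015).
\bibitem{LNR21} M.~Lewin, P.~T.~Nam, N.~Rougerie, \emph{Classical field theory limit of many-body quantum Gibbs states in 2D and 3D}, Invent. Math. 224 (2021).
\bibitem{Lia} H.~Liang, \emph{An upper-symbol approach to $\Phi^4_d$ limits of Bose gases}, arXiv:2609.26518.
\bibitem{LY} E.~H.~Lieb, J.~Yngvason, \emph{The ground state energy of a dilute two-dimensional Bose gas}, J. Stat. Phys. 103 (2001).
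\bibitem{Mac} O.~Macchi, \emph{The coincidence approach to stochastic point processes}, Adv. Appl. Probab. 7 (1975).
\bibitem{NYZ} P.~T.~Nam, Z.~Yang, X.~Zhu, \emph{$\mathcal P(\Phi)_2$ theory from many-body quantum Gibbs states}, arXiv:2607.23084.
\bibitem{NZZ} P.~T.~Nam, R.~Zhu, X.~Zhu, \emph{$\Phi^4_3$ theory from many-body quantum Gibbs states}, arXiv:2502.04884.
\bibitem{Nel} E.~Nelson, \emph{Probability theory and Euclidean field theory}, in: Constructive Quantum Field Theory, Lecture Notes in Physics 25, Springer, 1973.
\bibitem{PRS} N.~Prokof'ev, O.~Ruebenacker, B.~Svistunov, \emph{Critical point of a weakly interacting two-dimensional Bose gas}, Phys. Rev. Lett. 87 (2001).
\bibitem{Sim} B.~Simon, \emph{The $P(\Phi)_2$ Euclidean (Quantum) Field Theory}, Princeton University Press, 1974.
\end{thebibliography}

\end{document}
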